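# Birational wall-crossing and flux for Lagrangian isotopies via algebraic families in the Fukaya category

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a closed exact spin Lagrangian in a Weinstein manifold. We study the Lagrangians that can be reached from $L$ by an arbitrary Lagrangian isotopy, with no condition on flux or on holomorphic discs along the way. If such a Lagrangian $L'$ is again exact, we prove that $L$ and $L'$ satisfy the Arnold inequality, although they need not be Hamiltonian isotopic. If $L$ is graded, their tori of local systems are related by a birational map that matches isomorphic objects of the Fukaya category.

For graded $L$ we then describe the whole isotopy class. A generic brane on any member is isomorphic to a brane on the graph of a unique class in $H^1(L,\mathbb R)$. When $L$ is a torus, this class is a complete invariant of generic Floer theory, it is a piecewise linear local coordinate on the space of Lagrangians, and the birational maps preserve the logarithmic volume form. We also show that all non-unitary local systems on $L$ are realized by Lagrangian isotopies.

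## 1. Introduction

### 1.1. Motivation

By Banyaga's theorem, the flux of a symplectic isotopy of a closed manifold determines its endpoint up to Hamiltonian isotopy. The analogue for Lagrangian isotopies is false. The Weinstein manifold $\mathbb C^2\setminus\{xy=1\}$ contains exact tori of Clifford and Chekanov type. They are joined by a Lagrangian isotopy, necessarily of flux zero, but they are not Hamiltonian isotopic. They do become isomorphic in the Fukaya category when their local systems are matched by $(z_1,z_2)\mapsto(z_1,z_2(1+z_1))$; see [Aur, Sei13, PT]. We show that a correspondence of this kind exists for every Lagrangian isotopy between exact Lagrangians.

Kartal [Kar] proved that Floer cohomology depends algebraically on flux and local system when a Lagrangian is moved by isotopies of the ambient manifold $M$. These reach all nearby Lagrangians only if $H^1(M,\mathbb R)\to H^1(L,\mathbb R)$ is onto, and he poses the case of general Lagrangian isotopies in [Kar, §1.6]. For a general isotopy, family Floer theory [Fuk10, Abo, Tu, Yua20] provides a chain of analytic charts glued by power series. Each series converges only over a small range of fluxes, so the series cannot in general be composed to compare the two ends. We will see that a single algebraic torus nevertheless accounts for almost all branes in the chain.

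Throughout, $(M,\lambda)$ is a Weinstein manifold of finite type and dimension $2n\ge4$. Lagrangians are closed, connected, embedded, oriented and spin. A **Lagrangian isotopy** is any smooth isotopy through Lagrangian embeddings. In the **graded setting** we also assume $2c_1=0$ and equip Lagrangians with gradings. These structures are carried along isotopies.

Let $\Lambda=\mathbb C((T^{\mathbb R}))$ be the Novikov field, with valuation ring $\Lambda_0$, maximal ideal $\Lambda_+$ and unitary elements $U_\Lambda=\Lambda_0^\times$. We take $H_1(K)$ modulo torsion and write $\mathbb T_K=H^1(K,\mathbb G_m)$ for the torus with character lattice $H_1(K)$. In the graded setting, a **brane** on $K$ is a local system $\xi\in H^1(K,U_\Lambda)$. A statement holds for **generic** branes if it holds whenever the reduction $\bar\xi$ lies in some non-empty Zariski open subset of $\mathbb T_K(\mathbb C)$.

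### 1.2. Intersections and birational wall-crossing

**Theorem 1.1.** *Let $L,L'\subset M$ be exact Lagrangians that are Lagrangian isotopic.*

1. *They intersect. If they are transverse, then $\#(L\cap L')\ge\dim H^*(L,\mathbb Q)$.*
2. *In the graded setting there is a unique birational map $w:\mathbb T_{L'}\dashrightarrow\mathbb T_L$ such that $(L',z)\cong(L,w(z))$ in the exact Fukaya category for all $z$ in a non-empty Zariski open set. It is defined over $\mathbb Q$.*
3. *If in addition $L$ is a torus, then $w$ preserves $d\log z_1\wedge\dots\wedge d\log z_n$ up to sign.*

**Remark 1.2.** For Hamiltonian isotopies, (1) is due to Gromov and Floer. Statements (2) and (3) are known for Lagrangians related by mutations, where $w$ is computed in a local model [Aur, Sei13, STW, PT, Hic]. Here nothing is assumed about the isotopy.

### 1.3. Algebraicity of the sheaf of Floer cohomologies

In this subsection and the next, $L$ is exact and we are in the graded setting. Change $\lambda$ by an exact form so that it is the canonical form in a Weinstein neighborhood of $L$. The Liouville flow then extends this neighborhood to an embedding $T^*L\subset M$. For $v\in H^1(L,\mathbb R)$, let $L_v\subset M$ be the graph of a closed form in the class $v$. It is well defined up to Hamiltonian isotopy.

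**Theorem 1.3.** *All branes on the $L_v$ are unobstructed. Those on $L_v$ can be labelled $\mathcal L(z)$ by the points $z\in\mathbb T_L(\Lambda)$ of valuation $v$, so that the following holds. For every unobstructed brane $E$ in $M$, there is a finite complex of algebraic vector bundles on $\mathbb T_L$, over $\Lambda$, whose fiber at each $z$ has cohomology $HF(\mathcal L(z),E)$. If $E$ is exact, one can take the Floer complex of $E$ with $L$ carrying the possibly non-unitary local system $z$.*

This is the geometricity statement proposed in [Kar, §1.6], for the category of closed branes. For exact $L$, it replaces $H^1(M,\mathbb G_m)$ by $H^1(L,\mathbb G_m)$ in [Kar, Theorem 1.1].

### 1.4. A Lagrangian version of Banyaga's theorem

Let $\mathfrak{Lag}(L)$ be the set of Lagrangians that are Lagrangian isotopic to $L$. For any Lagrangian $K$ and small $u\in H^1(K,\mathbb R)$, write $K_u$ for the nearby graph of flux $u$.

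**Theorem 1.4.** *Let $K\in\mathfrak{Lag}(L)$. Every brane on $K$ is unobstructed, and there is a unique class $\Theta(K)\in H^1(L,\mathbb R)$ such that a generic brane on $K$ is isomorphic to a brane on $L_{\Theta(K)}$. The map $\Theta$ is invariant under Hamiltonian isotopy, vanishes on exact Lagrangians, and satisfies $\Theta(L_v)=v$. The function $u\mapsto\Theta(K_u)$ is continuous and piecewise integral affine.*

In particular, no Hamiltonian isotopy disjoins $K$ from $L_{\Theta(K)}$. One can regard $\Theta$ as the flux of an isotopy from $L$ to $K$, corrected so that it no longer depends on the isotopy. For tori we can say more.

**Theorem 1.5.** *Suppose that $L$ is a torus, and let $K,K'\in\mathfrak{Lag}(L)$.*

1. *If $\Theta(K)=\Theta(K')$, then a generic brane on either Lagrangian is isomorphic to a brane on the other. In particular $K\cap K'\neq\emptyset$, with at least $2^n$ points in the transverse case. If $\Theta(K)\ne\Theta(K')$, then generic branes on $K$ and $K'$ have zero Floer cohomology.*
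2. *The map $u\mapsto\Theta(K_u)$ is a local homeomorphism whose linear parts have determinant $\pm1$.*

**Corollary 1.6.** *Let $V\to Q$ be a Lagrangian torus bundle on a connected open set $V\subset M$. Suppose that one fiber is Lagrangian isotopic to an exact graded torus. Then $Q$ is homeomorphic to an open subset of $\mathbb R^n$, by a piecewise integral affine map that preserves volume. At most one fiber is exact.*

This applies to the regular part of a singular fibration, whatever its singular fibers are. For earlier work on Lagrangian flux, see [Ono, STV, BCL]. The description of affine structures by valuations that motivates $\Theta$ comes from [KS].

### 1.5. Algebraic families and analytic continuation

The proofs rest on a principle that also holds in closed manifolds and without gradings. Call a Lagrangian **totally unobstructed** if all its branes are unobstructed. An **algebraic family** is a family of summands of twisted complexes, built from finitely many branes and parametrized by a variety. "Almost every" means outside the zeros of a non-zero analytic function. Precise definitions follow in Sections 2 and 3.

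**Theorem 1.7 (Main abstract theorem).** *Let $K_0,K_1$ be Lagrangian isotopic in a closed symplectic manifold or a Liouville manifold. If $K_0$ is totally unobstructed, then so is $K_1$. In that case, an algebraic family that contains almost every brane on $K_0$ also contains almost every brane on $K_1$.*

For graded Lagrangians, the first assertion is due to Yuan [Yua24], and we prove it by his method of analytic continuation. For the second, we show that membership in an algebraic family is a constructible condition on each analytic chart, so that it too can be continued. Comparing algebraic and analytic families through Fukaya's trick, and using the constructibility of isomorphism loci, are ideas taken from [Kar].

**Corollary 1.8.** *Let $K$ be totally unobstructed, and suppose that a finite set of branes split-generates every brane on $K$.*

1. *A single algebraic family contains almost every brane on every Lagrangian that is Lagrangian isotopic to $K$.*
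2. *Suppose that the split closure of these generators is quasi-equivalent to $\operatorname{Perf}(Y)$ for a smooth $\Lambda$-variety $Y$. If almost every brane on $K$ is mirror to the skyscraper sheaf of a point, then the same holds throughout the Lagrangian isotopy class of $K$.*

### 1.6. Scope

The Lagrangians along an isotopy may bound holomorphic discs. All our results therefore use the virtual construction of Floer theory in characteristic zero. Fact 2.1 lists what we take from it. We classify objects of the Fukaya category rather than Hamiltonian isotopy classes: the example in §1.1 shows that $\Theta$ can take the same value on distinct classes.

### 1.7. Outline of the paper

Section 2 contains background. Section 3 proves Theorem 1.7 and Corollary 1.8. Section 4 places the local systems on an exact Lagrangian in an algebraic family and proves Theorem 1.1(1) and (2). Sections 5 and 6 prove Theorems 1.3 and 1.4. Section 7 treats tori.

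## 2. Background on Fukaya categories and affinoid algebras

### 2.1. Reminders on affinoid algebras

For a Lagrangian $K$, put $B_K=0$ in the graded setting and $B_K=\bigoplus_{j\ge1}H^{2j+1}(K,\mathbb C)$ otherwise. A **brane** on $K$ is a point
$$x=(\xi,b)\in\mathcal X_K:=H^1(K,U_\Lambda)\times(B_K\otimes\Lambda_+).$$
Let $P\subset H^1(K,\mathbb R)$ be a cube centered at $0$ in integral coordinates. Let $\mathcal O_P$ be the ring of series $f=\sum c_{\gamma,I}z^\gamma b^I$, with $\gamma\in H_1(K)$ and $c_{\gamma,I}\in\Lambda$, such that
$$\operatorname{val}c_{\gamma,I}+\langle u,\gamma\rangle\to\infty\qquad\text{for every }u\in P.$$
Write $\mathcal O_K$ for the case $P=\{0\}$. These rings are affinoid, hence Noetherian [BGR]. They are domains, because
$$\operatorname{val}_u f=\min_{\gamma,I}\big(\operatorname{val}c_{\gamma,I}+\langle u,\gamma\rangle\big)$$
is a valuation. For $f\neq0$, only finitely many terms attain this minimum as $u$ ranges over $P$. The substitution $z\mapsto T^uz$ embeds $\mathcal O_P$ in $\mathcal O_K$.

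By Krull's intersection theorem, a non-zero $f\in\mathcal O_K$ has non-zero Taylor series at every point. Its zero set in $\mathcal X_K$ is therefore nowhere dense. A statement holds for **almost every** brane if it holds outside such a set. In the graded setting, a generic $\xi$ satisfies $\operatorname{val}f(\xi)=\operatorname{val}_0f$, and in particular $f(\xi)\ne0$.

Call a bijection of $\mathcal X_K$ **admissible** if it is induced by an automorphism of $\mathcal O_K$. In the graded setting we also require it to have the form $\xi\mapsto\xi\exp f(\xi)$, where $f\in H^1(K)\otimes\mathcal O_K$ and $\operatorname{val}_0f>0$. Admissible maps form a group and preserve the meanings of "almost every" and "generic".

### 2.2. Reminders on Fukaya categories

Let $N$ be a closed symplectic manifold or a Liouville manifold. Let $\mathbb L$ be a finite collection of Lagrangians in **general position**, that is, pairwise transverse and without triple points. A tame almost complex structure $J$ and auxiliary choices determine a unital curved filtered $A_\infty$-category [FOOO09, AJ, Fuk25]. We use the de Rham version, pass to its canonical model, and call the result a **model** for $\mathbb L$.

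Thus $hom(K,K)=H^*(K,\Lambda)$, and $hom(K,K')$ is spanned by $K\cap K'$ for $K\neq K'$. There are operations $\mu^k_\beta$ with real coefficients, indexed by relative homology classes $\beta$ of polygons.

Given a brane $(\xi_K,b_K)$ on each $K$, the structure maps are obtained by summing the $\mu_\beta^k$ with weights
$$T^{\omega(\beta)}\prod_K\xi_K^{\partial_K\beta}$$
and inserting the $b_K$ in all possible ways. Here $\partial_K\beta$ is the part of the boundary on $K$, closed up by fixed paths in $K$. For degree reasons, only boundedly many $b_K$ can be inserted for a fixed $\beta$. Hence each structure constant, as a function of the brane on $K$, lies in $\mathcal O_K$. A brane is **unobstructed** if its curvature vanishes.

**Fact 2.1.** *Models have the following properties.*

**(F1)** *Non-constant polygons have positive area. The constant ones give the $A_\infty$-structure on $H^*(K)$ transferred from the de Rham algebra. They also make the product of the two generators attached to an intersection point equal to the top class, up to sign. The divisor axiom holds: inserting $c\in H^1(K,\Lambda_+)$ has the same effect as replacing $\xi$ by $\xi e^c$, up to rescaling the intersection points.*

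**(F2)** *A model restricts to a model for any subcollection. Two models for $\mathbb L$ are related by a filtered $A_\infty$-isomorphism, which is again a sum over classes $\beta$. With the divisor axiom, it gives admissible maps $F$ that preserve unobstructedness, and an equivalence sending $(K,x)$ to $(K,F(x))$.*

**(F3)** *If $K,K'\in\mathbb L$ are Hamiltonian isotopic, there is an admissible $F$ such that $(K,x)$ is unobstructed exactly when $(K',F(x))$ is, and the two are then isomorphic.*

**(F4)** *(Fukaya's trick.) Let $\psi$ be a compactly supported diffeomorphism, $C^1$-close to the identity, that takes $\mathbb L$ to a collection of Lagrangians. Transporting all choices by $\psi$ gives a model for $\psi(\mathbb L)$ with the same operations $\mu^k_\beta$. Only the areas change.*

**(F5)** *If $N$ is Liouville and all members of $\mathbb L$ are exact, then a model is quasi-isomorphic to the corresponding subcategory of the Fukaya category of [Sei08], compatibly with the weights $\xi^{\partial\beta}$.*

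For the construction, its invariance and (F3), see [FOOO09, Chapters 3–5], [FOOO20, Chapters 21–22] and [Fuk25]. For the divisor axiom, the form of $F$ and (F4), see [Fuk10, §13] and [Tu, Yua20]. Property (F5) is the usual comparison of perturbation schemes in the absence of bubbling. Some of these sources treat one Lagrangian, or record only the area and index of $\beta$. As usual, we apply the constructions class by class to the immersed union of $\mathbb L$. We will not need the isomorphisms in (F2) to be canonical.

The next lemma is the basic chart of family Floer theory; compare [Abo] and [Kar, §3.1].

**Lemma 2.2.** *Fix a model for $\mathbb L\cup\{K\}$. There is a cube $P$ with $0$ in its interior such that the structure constants, as functions of the brane on $K$, lie in $\mathcal O_P$. For $u\in P$, evaluating them at $(T^u\xi,b)$ gives the structure constants of the brane $(K_u,\xi,b)$ in a model for $\mathbb L\cup\{K_u\}$, after rescaling the intersection points on $K_u$. The restriction of this model to $\mathbb L$ does not depend on $u$.*

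*Proof.* Represent $u$ by closed forms depending linearly on $u$. By transversality there is, for small $u$, a smooth family of diffeomorphisms $\psi_u$ with $\psi_0=\mathrm{id}$ that preserve each member of $\mathbb L$ and take $K$ to $K_u$. Apply (F4). By Stokes' theorem,
$$\omega(\psi_u\beta)=\omega(\beta)+\langle u,\partial_K\beta\rangle+\sum_p\pm g_u(p).$$
Here $p$ runs over the corners on $K$, and $g_u(p)$ does not depend on $\beta$. Rescaling the generators removes the last sum. Gromov compactness for the transported model gives convergence at each $u\in P$. ∎

### 2.3. Reminders on exact Lagrangians

Suppose that $N$ is Liouville, and put $a_K=[\lambda|_K]$. The area of a polygon is $\sum_K\langle a_K,\partial_K\beta\rangle$ plus terms attached to its corners. After rescaling the generators, the structure constants therefore become series with *complex* coefficients in the variables $T^{a_K}\xi_K$ and $b_K$. We call these the **normalized** structure constants.

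If all the Lagrangians are exact, the corners determine the area. The normalized constants are then Laurent polynomials in the $\xi_K$ and polynomials in the $b_K$. The same holds for the isomorphisms in (F2). We can thus form objects $(K,y)$ for arbitrary points $y$ of $\mathbb T_K\times B_K$, over any commutative $\mathbb C$-algebra.

An exact $K$ bounds no non-constant discs. The structure transferred from a commutative dg algebra vanishes on shuffles [CG], so inserting the odd element $b$ produces neither curvature nor a differential. Hence $K$ is totally unobstructed, and over any field $k\supset\mathbb C$,
$$H^*hom\big((K,y),(K,y)\big)\cong H^*(K,k).\tag{2.1}$$

The Weinstein hypothesis enters only through the following result.

**Fact 2.3** ([GP], [Sei08, §18]). *Let $L\subset M$ be exact. There are a Liouville manifold $N$, an exact open embedding $M\subset N$, and Lagrangian spheres $S_1,\dots,S_m\subset N$ such that $\tau_{S_1}\cdots\tau_{S_m}(L)$ is Hamiltonian isotopic to a Lagrangian disjoint from $L$. Here $\tau_S$ denotes the Dehn twist. In the graded setting, the embedding respects gradings.*

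To recall the construction, one presents a large domain in $M$ as a Lefschetz fibration and takes its double cover branched along a fiber near the boundary. The spheres are the doubled thimbles, and the product of their twists exchanges the two lifts of $L$. The Liouville flow extends the embedding of the domain to $M$.

By the integrated maximum principle [AS, Lemma 7.2], a collection of Lagrangians in $M$ has the same model in $M$ and in $N$ for suitable $J$. We may therefore prove the results of §§1.2–1.4 in $N$.

## 3. Algebraic families and their continuation along isotopies

Fix a model and an unobstructed brane on each member of $\mathbb L$. Let $\mathcal C$ be the resulting $\Lambda$-linear category.

**Definition 3.1.** An **algebraic family** over $\mathbb L$ consists of an affine $\Lambda$-variety $Y$, a twisted complex $X$ over $\mathcal C\otimes\mathcal O(Y)$, and a cocycle $e\in hom^0(X,X)$ whose class is idempotent. For $y\in Y(\Lambda)$, let $E_y$ be the summand of $X_y$ cut out by $e_y$. The family **contains** a brane $E$ if $E\cong E_y$ for some $y$.

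**Lemma 3.2.** *In the situation of Lemma 2.2, suppose that the curvature of $K$ vanishes over $\mathcal O_P$. For any algebraic family over $\mathbb L$, there is a non-zero $h\in\mathcal O_P$ with the following property. Among the branes $(K_u,\xi,b)$ with $u\in P$ and $h(T^u\xi,b)\ne0$, the family contains either all or none.*

*Proof.* By Lemma 2.2 there is an object $\mathcal K$ over $\mathcal O_P$ that specializes to all these branes. Over $\mathcal O_P\otimes_\Lambda\mathcal O(Y)$, the morphism complexes between $X$ and $\mathcal K$ are free of finite rank. Consider the equations
$$\mu^1(f)=0,\qquad\mu^1(g)=0,\qquad\mu^2(f,g)=1_{\mathcal K}+\mu^1(p),\qquad\mu^2(g,f)=e+\mu^1(q).$$
The unknowns are a point of $Y$, degree zero morphisms $f:X\to\mathcal K$ and $g:\mathcal K\to X$, and homotopies $p$ and $q$. The equations define a scheme $Z$ of finite type over $\operatorname{Spec}\mathcal O_P$.

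Since $\Lambda$ is algebraically closed, the family contains $(K_u,\xi,b)$ exactly when the fiber of $Z$ over $(T^u\xi,b)$ is non-empty. By Chevalley's theorem, the image of $Z$ is constructible. As $\operatorname{Spec}\mathcal O_P$ is Noetherian and irreducible, either this image or its complement contains a non-empty set of the form $\{h\neq0\}$. ∎

*Proof of Theorem 1.7.* Let the family be defined over $\mathbb L$, in a model for $\mathbb L\cup\{K_0,K_1\}$. For $K$ in general position with $\mathbb L\cup\{K_0\}$, consider the following statement about a model for $\mathbb L\cup\{K_0,K\}$:

> $(*)$ The Lagrangian $K$ is totally unobstructed, and every algebraic family over $\mathbb L$ that contains almost every brane on $K_0$ contains almost every brane on $K$.

A change of model takes algebraic families to algebraic families and acts on branes by admissible maps. So $(*)$ is independent of the model, by (F2). By (F3), it depends only on the Hamiltonian isotopy class of $K$; two representatives can be compared through a third that is in general position with both. Thus $(*)$ makes sense for every $K$, and (F3) shows that it holds for $K_0$.

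Now fix $K$ in general position and apply Lemma 2.2, with $\mathbb L\cup\{K_0\}$ as the fixed collection. We claim that if $(*)$ holds for one $K_u$ with $u\in P$, then it holds for all of them.

The curvature vanishes after the injective substitution $z\mapsto T^uz$, so it vanishes over $\mathcal O_P$. Hence every $K_{u'}$ with $u'\in P$ is totally unobstructed. The model on $\mathbb L\cup\{K_0\}$ is the same for all $u'$, so the families occurring in $(*)$ are also the same. Take one, and let $h$ be as in Lemma 3.2. The function $h(T^{u'}z,b)$ is a non-zero element of $\mathcal O_K$ for every $u'$. Since the family contains almost every brane on $K_u$, the alternative "none" is excluded. So the family contains almost every brane on each $K_{u'}$, which proves the claim.

A Lagrangian that is $C^1$-close to $K$ is Hamiltonian isotopic to some $K_u$ with $u\in P$. The truth of $(*)$ is therefore locally constant along any Lagrangian isotopy, and $(*)$ holds for $K_1$. ∎

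*Proof of Corollary 1.8.* Twisted complexes of a fixed shape, together with a cocycle $e$ and a homotopy from $e^2$ to $e$, form an affine scheme of finite type. There are countably many shapes, so countably many algebraic families together contain all branes on $K$. By Lemma 3.2, each contains either almost every brane or only a nowhere dense set of them. By Baire's theorem, one contains almost every brane. Theorem 1.7 now gives (1).

For (2), let $Y^\circ\subset Y$ be an affine open set. The structure sheaf of the diagonal is perfect on $Y\times Y^\circ$, so it is a summand of a twisted complex of the generators with coefficients in $\mathcal O(Y^\circ)$. Hence the skyscraper sheaves of points of $Y^\circ$ form an algebraic family. Apply the preceding argument to a finite affine cover of $Y$. ∎

## 4. Exact Lagrangians and birational wall-crossing

Fix an exact $L\subset M$. Let $N$ and $\mathbb S=\{S_1,\dots,S_m\}$ be as in Fact 2.3, with the spheres perturbed into general position.

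**Proposition 4.1.** *There is an algebraic family $\{E_y\}$ over $\mathbb S$, parametrized by a non-empty affine open set $Y\subset\mathbb T_L\times B_L$ and defined over $\mathbb C$ in the normalized generators, such that $E_y\cong(L,y)$ for every point $y$ of $Y$ over any field containing $\mathbb C$. In the graded setting one can take $Y=\mathbb T_L$.*

*Proof.* Let $\mathbf L$ be the tautological object $(L,y)$ over the ring $\mathbb C[\mathbb T_L\times B_L]$. Write
$$\operatorname{Tw}_SE=\operatorname{Cone}\big(hom(S,E)\otimes S\to E\big).$$
The iterated twist $\mathbf C=\operatorname{Tw}_{S_1}\cdots\operatorname{Tw}_{S_m}\mathbf L$ is the cone of a morphism $ev:X\to\mathbf L$, where $X$ is a twisted complex of the spheres.

Specialize to a complex point $(z,0)$. By (F5) and Seidel's exact triangle [Sei08, §17], applied with rank one local systems, $\mathbf C$ becomes isomorphic to an object supported on $\tau_{S_1}\cdots\tau_{S_m}(L)$. By Fact 2.3, the finite free complex $hom(\mathbf L,\mathbf C)$ is acyclic at this point.

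Acyclicity is a Zariski open condition. Choose a non-empty affine open set $Y$ on which it holds, taking $Y=\mathbb T_L$ in the graded setting. Over $Y$ the differentials have constant rank, so the complex is acyclic over $\mathcal O(Y)$. Therefore $ev$ has a right inverse $s:\mathbf L\to X$ in cohomology. The idempotent $e=s\circ ev$ cuts out a summand isomorphic to $\mathbf L$, and this persists under specialization. ∎

This family contains almost every brane on $L$. In the graded setting, (F5) gives
$$H^*hom(E_z,E_{z'})\cong H^*(L;z'/z),\tag{4.1}$$
where the right side is cohomology with local coefficients. Its degree zero part is non-zero only if $z=z'$. So the $E_z$ are pairwise non-isomorphic over every field containing $\mathbb C$. Moreover, a change of model takes $E_z$ to $E_z$. Indeed, on $\mathbb S\cup\{L\}$ it has polynomial coefficients, and $F$ is the identity because there are no discs.

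*Proof of Theorem 1.1(1).* Disjoint Lagrangians are transverse, so it suffices to prove the inequality. Take a model for $\mathbb S\cup\{L,L'\}$. By Theorem 1.7, the family of Proposition 4.1 contains almost every brane on $L'$. Choose one such brane:
$$(L',x)\cong E_y\cong(L,y),\qquad y\in Y(\Lambda).$$
The point $y$ need not be unitary. However, all Lagrangians in this collection are exact, so by §2.3 the three objects lie in one category. By (2.1), the complex $hom((L,y),(L',x))$ has cohomology $H^*(L,\Lambda)$. It has one generator for each point of $L\cap L'$. ∎

*Proof of Theorem 1.1(2).* Let $\Gamma\subset\mathbb T_{L'}\times\mathbb T_L$ be the locus of pairs of isomorphic objects in the exact Fukaya category. Equations like those in Lemma 3.2 show that $\Gamma$ is constructible and defined over $\mathbb Q$. Distinct local systems on an exact Lagrangian give non-isomorphic objects, so both projections of $\Gamma$ are injective on geometric points.

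By the preceding proof, the image of $\Gamma(\Lambda)$ in $\mathbb T_{L'}(\Lambda)$ contains almost every unitary point. It is therefore Zariski dense. In characteristic zero, it follows that over a non-empty open subset of $\mathbb T_{L'}$ the set $\Gamma$ is the graph of a morphism $w$ defined over $\mathbb Q$. This morphism is injective and the two tori have the same dimension, so it is birational. Uniqueness follows from the injectivity of the first projection. ∎

## 5. Geometricity of non-unitary local systems

From now on we work in the graded setting. Lagrangians are put in general position by Hamiltonian perturbations without further comment. By Theorem 1.7, every member of $\mathfrak{Lag}(L)$ is totally unobstructed.

**Proposition 5.1.** *For every $v\in H^1(L,\mathbb R)$ and every model for $\mathbb S\cup\{L,L_v\}$, there is an admissible map $F$ such that*
$$(L_v,F(\xi))\cong E_{T^v\xi}\qquad\text{for all }\xi\in H^1(L,U_\Lambda).$$

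*Proof.* By (F2) and (F3), the statement depends only on $v$.

First let $v$ be small. Let $L^+$ be a Hamiltonian perturbation of $L$. By (F5), we have $(L^+,z)\cong(L,z)\cong E_z$ for all $z\in\mathbb T_L(\Lambda)$. Lemma 2.2, applied to $L^+$, identifies the brane $(L^+_v,\xi)$ with the object $(L^+,T^v\xi)$. This proves the statement for small $v$.

Next we rescale. For $s>0$, let $\sigma_s$ be the continuous automorphism of $\Lambda$ that fixes $\mathbb C$ and sends $T^r$ to $T^{sr}$. Fix any $v$, and let $K$ be a perturbation of $L_v$, so that $a_K=v$. For $s$ near $1$, the Lagrangian $K_{(s-1)v}$ is Hamiltonian isotopic to $L_{sv}$.

By Lemma 2.2, the normalized structure constants of $(K,\xi)$ and of $(K_{(s-1)v},\sigma_s\xi)$ are values of the same series with complex coefficients. They are evaluated at $T^v\xi$ and at $T^{sv}\sigma_s\xi=\sigma_s(T^v\xi)$, respectively. The family $\{E_z\}$ also has complex coefficients. Applying $\sigma_s$ to an isomorphism therefore gives
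$$(K,\xi)\cong E_z\iff(K_{(s-1)v},\sigma_s\xi)\cong E_{\sigma_sz}.$$
Conjugation by $\sigma_s$ preserves admissibility. Thus, for $s$ near $1$, the statement holds for $v$ if and only if it holds for $sv$. Its truth is locally constant along each open ray from the origin, and it holds near the origin. ∎

*Proof of Theorem 1.3.* For $z=T^v\xi$, put $\mathcal L(z)=(L_v,F(\xi))$, so that $\mathcal L(z)\cong E_z$. The complex $hom(X,E)$ is finite and free over $\Lambda[H_1(L)]$. Its homotopy summand cut out by $e$ is perfect, so it is represented by a finite complex of vector bundles. The fiber at $z$ has cohomology
$$H^*hom(E_z,E)\cong HF(\mathcal L(z),E).$$
If $E$ is exact, this summand is quasi-isomorphic to $hom(\mathbf L,E)$, by the proof of Proposition 4.1. ∎

## 6. The corrected flux

We first show that the coordinates of $\mathbb T_L$ continue meromorphically to every chart.

**Lemma 6.1.** *Let $K\in\mathfrak{Lag}(L)$. Fix a model for $\mathbb S\cup\{L,K\}$ and a cube $P$ as in Lemma 2.2. There are a point $w\in\mathbb T_L(\operatorname{Frac}\mathcal O_P)$ and a non-zero $h\in\mathcal O_P$ such that*
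$$(K_u,\xi)\cong E_{w(T^u\xi)}\qquad\text{whenever }u\in P\text{ and }h(T^u\xi)\ne0.$$

*Proof.* Let $Z$ be the scheme from the proof of Lemma 3.2, for the family $\{E_z\}$. By Theorem 1.7, its generic fiber over $\operatorname{Spec}\mathcal O_P$ is non-empty.

Let $\Omega$ be an algebraic closure of $\operatorname{Frac}\mathcal O_P$. By (4.1), all $\Omega$-points of the generic fiber have the same image $w\in\mathbb T_L(\Omega)$. This image is Galois invariant, so it is defined over $\operatorname{Frac}\mathcal O_P$. It extends to a morphism on a non-empty open subset of $\operatorname{Spec}\mathcal O_P$. The part of $Z$ lying over the graph of that morphism still has non-empty generic fiber. Chevalley's theorem supplies $h$. ∎

*Proof of Theorem 1.4.* Regard $w$ as a homomorphism $H_1(L)\to(\operatorname{Frac}\mathcal O_P)^\times$, and define
$$\Theta(K_u)=\operatorname{val}_u\circ\,w\in H^1(L,\mathbb R).\tag{6.1}$$
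For generic $\xi$, we have $h(T^u\xi)\ne0$, and $w(T^u\xi)$ has valuation $\Theta(K_u)$. By Lemma 6.1 and Proposition 5.1, the brane $(K_u,\xi)$ is then isomorphic to a brane on $L_{\Theta(K_u)}$.

By Proposition 5.1 and (4.1), no brane on $L_v$ is isomorphic to a brane on $L_{v'}$ for $v'\ne v$. This proves uniqueness, and shows that $\Theta$ is independent of all choices. Together with (F3), it gives Hamiltonian invariance and $\Theta(L_v)=v$.

If $K$ is exact, then $w$ is the rational map of Theorem 1.1(2). Its coefficients are rational numbers, so $\Theta(K)=0$.

Finally, each component of (6.1) is a difference of two minima of finitely many integral affine functions of $u$. It is therefore continuous and piecewise integral affine. ∎

## 7. Lagrangian tori and the volume form

Suppose that $L$ is a torus. Let $K\in\mathfrak{Lag}(L)$ and $v=\Theta(K)$, and take a model for $\mathbb S\cup\{L,K,L_v\}$. With $w$ as in Lemma 6.1 and $F$ as in Proposition 5.1, put
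$$w'(\xi)=F\big(T^{-v}w(\xi)\big).$$
There is a non-empty Zariski open set $U\subset\mathbb T_K(\mathbb C)$ such that $w'(\xi)$ is defined and
$$(K,\xi)\cong(L_v,w'(\xi))$$
whenever $\bar\xi\in U$.

We choose $U$ to avoid the zeros of the leading terms of $h$ and of the numerators and denominators of $w$. Then, on each residue polydisc $\xi\exp(\Lambda_+^n)$ over $U$, the map $w'$ is given by power series with coefficients in $\Lambda_0$. It reduces to a morphism $\bar w:U\to\mathbb T_L(\mathbb C)$. Let
$$D=\frac{\partial\log w'}{\partial\log\xi}:H^1(K,\Lambda)\to H^1(L_v,\Lambda)$$
be its logarithmic derivative at such a point $\xi$.

**Lemma 7.1.** *In integral bases, $\det D\in\pm1+\Lambda_+$.*

*Proof.* Write $E=(K,\xi)$ and $E'=(L_v,w'(\xi))$. By (4.1), both have self-Floer cohomology of dimension $2^n$. Hence the differentials on $hom(E,E)=H^*(K,\Lambda)$ and $hom(E',E')=H^*(L_v,\Lambda)$ vanish. Choose cocycles $f:E\to E'$ and $g:E'\to E$ that are inverse in cohomology. They define an isomorphism of graded algebras
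$$\Phi:HF(E,E)\to HF(E',E'),\qquad a\mapsto f\circ a\circ g.$$

*Step 1: in degree one, $\Phi=\pm D$.* For $c\in H^1(K,\mathbb C)$, consider the complex
$$hom\big((K,\xi e^{tc}),(L_v,w'(\xi e^{tc}))\big).$$
Its differential has entries in $\Lambda_0[[t]]$. Its cohomology has dimension $2^n$ for every $t\in\Lambda_+$, so the rank of the differential at $t=0$ is its generic rank. Consequently $f$ extends to a cocycle $f_t$ over $\Lambda[[t]]$.

Differentiate $\mu^1(f_t)=0$ at $t=0$. By the divisor axiom, this shows that $\mu^2(Dc,f)\pm\mu^2(f,c)$ is exact, with a sign independent of $c$. The rescaling of generators in (F1) contributes only an exact term. Hence $\Phi(c)=\pm Dc$.

*Step 2: in degree $n$, $\Phi$ is multiplication by an element of $\pm1+\Lambda_+$.* For $a\in hom^k(E',E)$ and $a'\in hom^{n-k}(E,E')$, put
$$\langle a,a'\rangle=\int_K\mu^2(a,a'),\qquad\langle a,a'\rangle'=\int_{L_v}\mu^2(a',a).$$
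By the $A_\infty$-relations, the two differentials are adjoint up to sign for each pairing. By (F1), in the unnormalized bases of intersection points, both pairings have matrices over $\Lambda_0$ that reduce to diagonal matrices with entries $\pm1$.

It follows that $\langle a,a'\rangle'=\langle Ga,a'\rangle$ for a degree-preserving matrix $G$ over $\Lambda_0$ whose reduction is again diagonal with entries $\pm1$. Thus all eigenvalues of $G$ lie in $\pm1+\Lambda_+$. Moreover, $G$ commutes with the differential up to a sign in each degree. It therefore acts on the line $HF^0(E',E)=\Lambda g$, by one of its eigenvalues $\kappa$.

Let $p$ be the top class of $K$, and take $a=g$ and $a'=f\circ p$. Then $\langle a,a'\rangle=\pm1$, while $\langle a,a'\rangle'=\pm\int_{L_v}\Phi(p)$. Hence $\int_{L_v}\Phi(p)=\pm\kappa$.

*Step 3: comparison.* On each torus, the Floer product reduces to the cup product modulo $\Lambda_+$. Apply $\Phi$ to the product of an integral basis of $H^1(K)$, and reduce modulo $\Lambda_+$. Since $D$ has entries in $\Lambda_0$, Step 1 gives $\pm\det\bar D$ times the top class. Step 2 gives $\pm1$ times the top class. ∎

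In particular, the logarithmic Jacobian determinant of $\bar w$ is the constant $\pm1$.

*Proof of Theorem 1.1(3).* For $K=L'$ we have $v=0$, and $\bar w$ is the birational map $w$ itself. ∎

*Proof of Theorem 1.5.* The morphism $\bar w$ is étale, so $\bar w(U)$ is Zariski open. On each residue polydisc over $U$, Lemma 7.1 shows that the power series of $w'$ has an inverse with coefficients in $\Lambda_0$. Thus $w'$ maps this polydisc onto a full residue polydisc. Every brane on $L_v$ with reduction in $\bar w(U)$ is therefore isomorphic to a brane on $K$.

Suppose that $\Theta(K')=v$. The same argument gives a non-empty Zariski open set of reductions of branes on $L_v$ that come from $K'$. Since $\bar w$ is dominant, it sends a generic $\bar\xi$ into this set. So a generic brane on $K$ is isomorphic to a brane on $K'$, and conversely by symmetry. The Floer cohomology of such a pair has dimension $2^n$, which gives the intersection bound.

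If $\Theta(K')\ne v$, then generic branes on $K$ and $K'$ are isomorphic to $E_z$ and $E_{z'}$ with $z\ne z'$. On a torus, the group (4.1) then vanishes. This proves (1).

For (2), identify $K$ with a flat torus and represent the classes $u$ by constant forms. The graphs $K_u$ are then pairwise disjoint, so (1) shows that $u\mapsto\Theta(K_u)$ is injective. It is a local homeomorphism by invariance of domain.

For $u$ outside finitely many hyperplanes, each numerator and denominator of $w$ has a unique monomial of least valuation. The morphism $\bar w$ attached to $K_u$ is then a monomial map up to constant factors. By (6.1), its exponent matrix is the linear part of $\Theta$ near $u$. Lemma 7.1 shows that this matrix has determinant $\pm1$. ∎

*Proof of Corollary 1.6.* Since $Q$ is connected, all fibers belong to $\mathfrak{Lag}(L)$, where $L$ is the given exact torus. The value of $\Theta$ on a fiber does not depend on how the spin structure and grading are transported to it. Indeed, a change of spin structure on a torus multiplies $\xi$ by a sign character, and by (4.1) no shift of $E_z$ is isomorphic to $E_{z'}$ for $z'\ne z$.

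We thus obtain a map $\Theta:Q\to H^1(L,\mathbb R)$. Distinct fibers are disjoint, so it is injective by Theorem 1.5(1). Action coordinates on $Q$ are flux coordinates. By Theorems 1.4 and 1.5(2), the map is therefore an open embedding that is piecewise integral affine and preserves volume. Every exact fiber maps to $0$, so there is at most one. ∎
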